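\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\allowdisplaybreaks

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Exponential localization at all energies for the two dimensional Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove complete localization for the Anderson Hamiltonian $H^\omega=\Delta+\omega$ on $\ell^2(\ZZ^2)$. The variables $\{\omega_x\}$ are i.i.d., and their density is only assumed to have compact support and bounded variation, so the disorder may be arbitrarily weak. We show that the eigenfunction correlator of the whole spectrum decays exponentially in expectation. Hence the spectrum is simple and pure point, all eigenfunctions decay exponentially, and strong dynamical localization holds at all energies.
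\end{abstract}

\section{Introduction}

Much of the finer spectral theory of Anderson models applies only where the spectrum is singular or localized. Simon \cite{S94} showed that eigenvalues are simple, and Jak\v{s}i\'c-Last \cite{JL} that the singular spectrum is simple. Naboko-Nichols-Stolz \cite{NNS} and Mallick \cite{Mal} obtained multiplicity bounds for perturbations of higher rank. Where the Green function decays exponentially, the local statistics is Poisson by Minami \cite{Min}, and compound Poisson in higher rank by Hislop-Krishna \cite{HK}.

This leaves the question of how much of the spectrum these theorems describe. In dimension at least two, the methods of Fr\"ohlich-Spencer \cite{FS} and Aizenman-Molchanov \cite{AM} give exponential decay at large disorder and near spectral edges. The scaling theory of Abrahams-Anderson-Licciardello-Ramakrishnan \cite{AALR} predicts that in dimension two it holds at every energy and every disorder. The spectral part of this prediction is Problem 2 of Simon's list \cite{S00}.

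A recent preprint of OpenAI \cite{OA} proves that the spectrum in dimension two is pure point when the potential is uniformly distributed on an interval. It reaches this through a fractional moment estimate at fixed energy, and it asserts neither exponential decay of eigenfunctions nor dynamical localization. Here we prove both, for a general class of distributions which contains the uniform ones.

The operator acts on $\ell^2(\ZZ^2)$ by
\begin{equation}\label{op}
(H^\omega u)(x)=\sum_{|y-x|=1}u(y)+\omega_xu(x),
\end{equation}
where $\{\omega_x\}$ are i.i.d.\ with density $\rho$. Our result is the following.

\begin{theorem}\label{main}
Let $\rho$ have compact support and bounded variation. There are $C,\xi\in(0,\infty)$ such that for all $x,y\in\ZZ^2$
\begin{equation}\label{corr}
\EE\Big[\sup_{|g|\le1}|\langle\delta_x,g(H^\omega)\delta_y\rangle|\Big]\le Ce^{-|x-y|/\xi},
\end{equation}
where the supremum is over Borel functions on $\RR$.
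\end{theorem}

The hypothesis is invariant under scaling of the potential, so every non-zero strength of disorder is covered.

\begin{corollary}\label{cor}
Under the same hypothesis:
\begin{enumerate}
\item Almost surely $H^\omega$ has simple spectrum and an orthonormal basis of exponentially decaying eigenfunctions.
\item $\EE\sup_t\sum_x|x|^n|\langle\delta_x,e^{-\iota tH^\omega}\delta_0\rangle|^2<\infty$ for every $n>0$.
\item The local eigenvalue statistics is Poisson at every energy where the integrated density of states has a positive derivative.
\end{enumerate}
\end{corollary}

We obtain no explicit bound on $\xi$. Singular distributions and perturbations of higher rank are not covered.

\subsection{Ideas of proof}

An imaginary potential $-\iota a$ turns sites into leads of a unitary scattering matrix, as in the voltage probe model \cite{Bu,BB}. The transmission probabilities define a Dirichlet form $\En$. We remove the absorption gradually, show that the mean of $\En$ hardly increases, and then show that the limiting conductivity is zero.

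This plan is due to \cite{OA}. So is the use of rare resonant cells, of an adaptive test function together with a logarithmic cutoff and an analytic test, and of shifts which preserve the support of $\rho$. Lemma \ref{super} is a differential form of the one-port identity in \cite{OA}. We carry out the plan as follows, and no statement of \cite{OA} is assumed.

The form $\En$ is superharmonic in the complex potential at one site. If $\rho$ were Lebesgue measure, its mean would therefore decrease with the absorption. For a density of bounded variation, integration by parts leaves an error. We build an explicit potential which traps a wave at the centre of a square, and which leaves the potential on the nodal lines of that wave random (lemma \ref{trap}). Absorption is put at the centre of the trap and on the rim of the square. The error made at the centre is small compared with the energy carried by the rim. The error made on the rim is small compared with the energy carried by the centre and by nearby rims (lemma \ref{cell}). The relative errors are summable over a sequence of scales.

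Once the conductivity vanishes, the transmission through each of a sequence of concentric annuli is small. These transmissions multiply, so the Green function decays faster than any power, and a finite volume criterion gives exponential decay. Dimension two is needed for two facts: thick annuli have small capacity, and a shift of size $1/N$ in a box of side $N$ changes the law of the potential by a density bounded in $L^2$.

The second section reduces localization to the smallness of one transmission coefficient. The third section proves this smallness and the theorem. The local estimates are in the fourth section, and the two theorems quoted from the literature are in the appendix.

\section{Criterion for localization}

Fix $E\in\RR$. Constants $C,c>0$ depend only on $\rho$ and $E$. We write $H_\Lambda$ for the restriction of $H^\omega$ to $\Lambda$, $\norm{\cdot}_2$ for the Hilbert-Schmidt norm, and $Q(r)=[-r,r)^2\cap\ZZ^2$. An \emph{absorption} is a possibly random function $a:\Lambda\to[0,4]$. For finite $\Lambda$ set
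$$L=H_\Lambda-E-\iota a,\qquad G=L^{-1},\qquad S=I+2\iota a^{1/2}Ga^{1/2}.$$
A null vector of $L$ vanishes on $\supp a$, so it is a null vector of $H_\Lambda-E$. Hence $G$ exists almost surely. When a Schur complement is needed, one may add a small constant to $a$ and let it tend to zero. We have
\begin{equation}\label{ward}
\Im G=GaG^*,\qquad S^T=S,\qquad SS^*=I,\qquad\norm{a^{1/2}Ga^{1/2}}\le1.
\end{equation}

Our goal is the following property of $E$.
\begin{quote}
(P) For every $A$ there are arbitrarily large $r$ such that $\EE|(H_{Q(r)}-E)^{-1}(0,y)|^{1/8}\le r^{-A}$ for all $y$ in the outermost layer of $Q(r)$.
\end{quote}

\begin{lemma}\label{edge}
If $E\notin(-4,4)+\supp\rho$, then (P) holds.
\end{lemma}
\begin{proof}
Almost surely $|\omega_x-E|>4$ for all $x$, so $\vartheta=\EE[4/|\omega_0-E|]<1$. Expand the resolvent in walks inside $Q(r)$. A walk with $n$ steps from $0$ to $y$ visits at least $r$ distinct sites, so the modulus of its weight has mean at most $4^{-n}\vartheta^r$. The sum of $4^{-n}$ over all walks is the mean exit time of simple random walk, which is $O(r^2)$.
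\end{proof}

From now on $E\in(-4,4)+\supp\rho$. Take the lower semicontinuous version of $\rho$, so that $\{\rho>0\}$ is open. Fix a prime $q\ge5$ and an integer $0<n_*<q$ with
\begin{equation}\label{vstar}
v_*=E-4\cos(\pi n_*/q)\in\{\rho>0\}.
\end{equation}
Approximating $\rho$ from below, write it as a mixture of densities
$$\rho=\alpha_0\rho_0+\alpha_1\rho_1+\alpha_2\rho_2,\qquad\alpha_1=1-2^{-16},\quad\alpha_0,\alpha_2>0,$$
where $\rho_1,\rho_2\in C_c^\infty(\{\rho>0\})$ and $\rho_2(v_*)>0$. All three have bounded variation. We sample i.i.d.\ \emph{labels} $\chi_x\in\{0,1,2\}$ with these weights, and then sample $\omega_x$ from $\rho_{\chi_x}$. A \emph{probe} is a function $p(x)=p_0(x)1_{\chi_x=1}$ with deterministic $p_0(x)\in[0,1]$. Labels have two uses.

\emph{Shifts.} The density of $\omega_x+h1_{\chi_x=1}$ is $\rho+\alpha_1(\rho_1(\cdot-h)-\rho_1)$, which is $\rho\cdot(1+O(h))$ uniformly for small $h$. So for a small deterministic function $h$, the laws of the potentials $\omega$ and $\omega+h1_{\chi=1}$ are equivalent. The density of either law with respect to the other has second moment at most
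\begin{equation}\label{shift}
\exp\Big(C\sum_xh(x)^2\Big).
\end{equation}

\emph{Height functions.} Consider an annulus $Q(r+n)\setminus Q(r)$ with $n\ge r/2$. Call one of its edges active if both endpoints have label $1$. Let $g(x)$ be the least number of active edges on a path from $Q(r)$ to $x$, truncated at $\lfloor n/4\rfloor$. Then $g$ changes only across active edges, and by at most one. It vanishes on $Q(r)$ and on its neighbours.

A self-avoiding path of $n$ sites in the annulus with fewer than $n/4$ active edges has at least $n/4$ labels different from $1$. So, except with probability $Cn^2\,4^n2^n2^{-4n}\le Ce^{-cn}$, the function $g$ equals $\lfloor n/4\rfloor$ on the last layer of the annulus and beyond. In that case we call $g$ a height function.

Now set $p_r=r^{-1}1_{Q(3r)\setminus Q(r)}1_{\chi=1}$, and define the transmission
$$t(r)=\big\|p_r^{1/2}\big(H_{Q(8r)\setminus Q(2r)}-E-\iota p_r-\iota p_{4r}\big)^{-1}p_{4r}^{1/2}\big\|_2,$$
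with the probes restricted to $Q(8r)\setminus Q(2r)$.

\begin{lemma}\label{crit}
If $\max_{0\le k\le\log_4N}\EE\,t(4^kN)^2\to0$ along a sequence of integers $N\to\infty$, then (P) holds.
\end{lemma}
\begin{proof}
Let $\epsilon$ denote this maximum. Put $m=\lfloor\log_4N\rfloor$, $r_k=4^kN$ and $\Pi_k=p_{r_k}^{1/2}$. For $s_0,\dots,s_{m-1}\in[0,1]$ define
$$G_k=\Big(H_{Q(2r_k)}-E+\sum_{i<k}s_i\Pi_i^2-\iota\Pi_k^2\Big)^{-1},\qquad Z_k=\norm{\Pi_kG_k\delta_0}.$$
Since $Z_k^2=\Im G_k(0,0)$, averaging over $\omega_0$ gives $\EE Z_k^2\le C$.

Except with probability $Ce^{-cN}$, all the annuli $Q(2r_k)\setminus Q(r_k)$ and $Q(3r_k)\setminus Q(2r_k)$ have height functions. Rescaling them gives a cutoff $\theta_k$ which falls from $1$ to $0$ in the first annulus, and a cutoff $\theta_k'$ which rises from $0$ to $1$ in the second. Each has commutator with $\Delta$ of the form $\Pi_kB\Pi_k$, with $\norm B\le C$.

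Let $\tilde G$ be $G_{k+1}$ with $s_k$ replaced by $-\iota$, and let $G'$ be the resolvent defining $t(r_k)$. Then
\begin{align*}
\tilde G\delta_0&=\theta_kG_k\delta_0-\tilde G[\Delta,\theta_k]G_k\delta_0,\\
\tilde G\Pi_{k+1}&=\theta_k'G'\Pi_{k+1}-\tilde G[\Delta,\theta_k']G'\Pi_{k+1}.
\end{align*}
Set $M_1=\Pi_{k+1}\tilde G\Pi_k$ and $M_2=\Pi_k\tilde G\delta_0$. As $\norm{\Pi_k\tilde G\Pi_k}\le1$, these identities give
$$\norm{M_1}_2\le Ct(r_k),\qquad\norm{M_2}\le CZ_k,\qquad\norm{\Pi_{k+1}\tilde G\delta_0}\le Ct(r_k)Z_k.$$
Using the resolvent equation twice,
$$\Pi_{k+1}G_{k+1}\delta_0=\Pi_{k+1}\tilde G\delta_0-(s_k+\iota)M_1M_2+(s_k+\iota)^2M_1(\Pi_kG_{k+1}\Pi_k)M_2.$$
On $\supp\Pi_k$ the middle factor is $(s_k+A)^{-1}$, where $\Im A\le0$ and $A$ does not depend on $s_k$. So theorem \ref{weak} gives
$$\int_0^1Z_{k+1}^{1/2}\,ds_k\le C\,t(r_k)^{1/2}Z_k^{1/2}.$$
The variables $Z_0,t(r_0),t(r_1),\dots$ are independent. Iterating, and using $\EE Z_m^2\le C$ on the exceptional event, we get
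$$\EE\int Z_m^{1/2}\,ds\le C^m\epsilon^{m/4}+Ce^{-cN}.$$
By \eqref{shift} and Cauchy-Schwarz, the unshifted variable satisfies
$$\big(\EE Z_m^{1/4}|_{s=0}\big)^2\le C^m\big(\epsilon^{m/4}+e^{-cN}\big).$$
Along our sequence this is eventually smaller than any negative power of $N$.

Finally let $G=(H_{Q(2r_m)}-E)^{-1}$ and let $y$ lie in the outermost layer. Applying $H_{Q(2r_m)}-E$ to $\theta_mG_m\delta_0$ at $s=0$ gives $|G(y,0)|\le C\norm{G\delta_y}Z_m$ outside the exceptional event. Lemma \ref{onesite}(1) gives $\EE\norm{G\delta_y}^{1/4}\le Cr_m^2$. Since $r_m\le N^2$, Cauchy-Schwarz yields (P).
\end{proof}

\section{Proof of main result}

For functions $f,g$ on $\ZZ^2$ with values in $\RR$ or $\RR^2$, set
\begin{align*}
\En(f,g)&=\sum_{x,y}|S_{xy}|^2(f(x)-f(y))\cdot(g(x)-g(y)),\qquad\En(f)=\En(f,f),\\
W_x(f)&=\sum_ya_y|G(x,y)|^2|f(y)-f(x)|^2.
\end{align*}
Thus $\En(f)=4\sum_xa_xW_x(f)$. Let $D(f)$ be the sum of $|f(x)-f(y)|^2$ over the edges within distance $10$ of $\Lambda$. We write $X(x)=x$.

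Given $F$, and a finite family $\mathcal F$ of functions with $|f(x)-f(y)|\le|F(x)-F(y)|$ for all $x,y$, define the smoothed minimum
\begin{equation}\label{U}
U=-\log\sum_{f\in\mathcal F}e^{-\En(f)}.
\end{equation}
The choice $\mathcal F=\{F\}$ gives $U=\En(F)$.

Fix a large even integer $R_0$ and put $R_j=R_{j-1}^{10}$. For $j\ge1$, a $j$-\emph{cell} is a square $B=R_jn+[0,R_j)^2$ with $n\in\ZZ^2$. The \emph{depth} $d(x)$ of $x\in B$ is its distance to $\ZZ^2\setminus B$. The \emph{rim} of $B$ is $\Gamma_B=\{d\le2\}$ and its \emph{core} is $\{d>2R_{j-1}\}$. By $B_{+n}$ we denote the sites of $\Lambda$ within $\ell^1$ distance $n$ of $B$.

Before lemma \ref{trap} we define a site $z_B$ in the core, a number $\kappa_j=e^{-cR_j}$ and an event $\Tr_B$. The event has probability at least $e^{-2R_j^4}$. It depends only on the variables in the core, and not on $\omega_{z_B}$. Set
\begin{gather*}
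b_B=1_{\Tr_B}\big(1_{\{z_B\}}+\kappa_j^{7/4}1_{\Gamma_B}\big)+\varepsilon_j1_{\Gamma_B},\\
\varepsilon_j=\kappa_j^{7/4}\PP(\Tr_B),\qquad\lambda_j=e^{-R_j^2}.
\end{gather*}
Note that $\lambda_j\varepsilon_j\ge e^{-2R_j^5}$. A union of $j$-cells is \emph{at level} $j$ if, apart from a possible probe, its absorption is $\lambda_j\sum_Bb_B$. A site $x$ is \emph{free} if the absorption does not depend on $\omega_x$. For free sites $\EE\,\Im G(x,x)\le C$, by lemma \ref{onesite}(1).

\begin{lemma}\label{raise}
Let $j<J$. Let $\Lambda$ be a finite union of $J$-cells, each at level $j$ or $J$, with any probe. Suppose the cells at level $J$ form squares or square annuli which touch neither each other nor $\ZZ^2\setminus\Lambda$. Let $Z$ be the set of sites within distance $6$ of an inner corner of one of the annuli.

If a union $A$ of $J$-cells is raised from level $j$ to level $J$, then $\EE U$ increases by at most
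$$C2^{-j}\Big(\EE\En(F)+D(F)+\sum_{y\in Z}\sup\EE W_y(F)\Big).$$
Here $\En(F)$ refers to the initial absorption. The supremum is over absorptions which agree with it outside $A$ and leave $y$ free.
\end{lemma}
\begin{proof}
We pass from level $k$ to level $k+1$ on $A$, for $k=j,\dots,J-1$. Within a $(k+1)$-cell, call a $k$-cell outer if it touches the boundary and inner otherwise. In all $(k+1)$-cells of $A$ at once, change the coefficients of the functions $b_B$ as follows.
\begin{enumerate}
\item Lower the coefficient of the inner cells from $\lambda_k$ to $e^{-R_k^{60}}$, and then to $0$.
\item Raise the coefficient of the large cell from $0$ to $\lambda_{k+1}$.
\item Lower the coefficient of the outer cells from $\lambda_k$ to $e^{-R_k^{60}}$, and then to $0$.
\end{enumerate}
On the rim of the large cell the absorption is at least $e^{-R_{k+1}}$ in steps 1 and 2, and at least $e^{-2R_{k+1}^5}$ in step 3. Also $R_k^{60}=R_{k+1}^6$. So lemma \ref{uc}(3) covers step 2 and the two descents to $0$. If each is run linearly for a unit time, $U$ changes at a rate at most $e^{-R_{k+1}}(\En(F)+D(F))$.

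During the other two descents, let $\lambda$ be the current coefficient and apply lemma \ref{cell} to each cell $B$ being lowered. We must control the terms $\norm{u(y)}^2$ with $y\in B_{+2}\setminus B$ which appear there. Let $\mathcal R$ be the union of those rims on which the deterministic part of the absorption is at least $\lambda\varepsilon_k$.

If $y\notin\mathcal R$, then $y$ lies in a square of removed inner cells or in a region at level $J$, within distance two of its boundary. The two layers bordering that part of the boundary belong to $\mathcal R$. Unless $y\in Z$, the walk of lemma \ref{uc}(1) reaches these layers in two steps. So $\norm{u(y)}$ is at most $C$ times the maximum of $\norm u$ over nearby sites of $\mathcal R$.

Multiply by $\lambda$, sum over $B$, and use \eqref{nearfar} at these free sites. The result is
$$-\lambda\frac d{d\lambda}\EE U\le Ce^{-R_{k-1}}\Big(\EE\En(F)+D(F)+\sum_{y\in Z}\EE W_y(F)\Big).$$
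The range of $\log\lambda$ has length at most $R_{k-1}^{600}$. So, for $R_0$ large, the integrated rate over the whole passage from $k$ to $k+1$ is at most $2^{-k}$. Gronwall's inequality for the choice $U=\En(F)$ bounds $\EE\En(F)$ along the path. Inserting that bound proves the lemma for general $U$.
\end{proof}

Suppose all of $\Lambda$ is at level $j$, where $\Lambda=\ZZ^2$ is allowed. Lemma \ref{uc}(2) gives $\norm G\le M_j$ with $M_j$ deterministic. Conjugating $L$ by an exponential weight then gives
\begin{equation}\label{ct}
|G(x,y)|\le2M_je^{-c|x-y|/M_j}.
\end{equation}
Since $\En(f)=4\norm{a^{1/2}G[H_\Lambda,f]Ga^{1/2}}_2^2$, we have $\En(f)\le CD(f)$ at level $1$. Lemma \ref{raise}, with $Z$ empty, shows that at every level and with any probe
\begin{equation}\label{ohm}
\EE\En(f)\le CD(f).
\end{equation}
By \eqref{ct} and periodicity, in the absence of probes the limit
$$\sigma_j=\lim|\Lambda|^{-1}\EE\En(X)\qquad\text{(at level $j$)}$$
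exists along unions of $j$-cells whose boundary is $o(|\Lambda|)$. Lemma \ref{raise} and \eqref{ohm} give $\sigma_J\le\sigma_j+C2^{-j}$ for $J>j$. Hence $\sigma=\lim_j\sigma_j$ exists.

\begin{lemma}\label{zero}
$\sigma=0$.
\end{lemma}
\begin{proof}
Suppose $\sigma>0$. We will fix a large integer $K$ in terms of $\sigma$. Then we take $j$ large, then $J$ large, and then $\Lambda$ large.

Put $N=R_J$ and $P=4K^2N$. Let $\Lambda$ be a square tiled by translates of $Q(P/2)$. In each translate call $Q(N)$ the island and $Q(K^2N)\setminus Q(N)$ the moat. The rest of $\Lambda$ is the mainland. We list the levels of the islands, moats and mainland in this order, and consider the states
$$\mathsf A=(j,j,j),\quad\mathsf B=(j,J,j),\quad\mathsf C=(J,J,j),\quad\mathsf D=(J,J,J).$$
Let $\mathsf B'$ and $\mathsf C'$ be $\mathsf B$ and $\mathsf C$ with the level $J$ absorption deleted.

\medskip\noindent{\bf Step 1: range of transmission.}
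Suppose the mainland is at level $j$. In each coordinate direction, every period contains at least $N/R_j$ lines of the $j$-cell grid lying wholly in the mainland. The edges crossing them have endpoints on rims. Apply lemma \ref{flux} to the half planes bounded by these lines. For $J$ large and $m\ge2$ it gives
\begin{equation}\label{range}
\sum_{|y-x|_\infty\ge mP}a_y|G(y,x)|^2\le C2^{-m}\sum_ya_y|G(y,x)|^2.
\end{equation}
If $x$ lies on an island, that island and its moat may be omitted from the last sum.

In particular $\EE W_x(X)\le CP^2$ for free $x$. The level $J$ absorption is carried by free sites. So by lemma \ref{super}, deleting it changes $\EE U$ by at most $C\lambda_JP^2|\Lambda|$ when $F=CX$. If $|f|\le2$ and $f$ is constant outside one period, then \eqref{range} shows that the deletion changes $\EE\En(f)$ by at most $C\lambda_JP^2$. Note that $\lambda_JP^2\to0$.

\medskip\noindent{\bf Step 2: the function $X$ is not harmonic.}
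Put the origin at the centre of one island. Let $\phi$ be a $C$-Lipschitz function equal to $X$ on $Q(N)$ and to zero outside $Q(2N)$. We claim that in the state $\mathsf B'$
\begin{equation}\label{nonharm}
\EE|\En(X,\phi)|\ge c_*P^2,
\end{equation}
where $c_*>0$ does not depend on $j$, $J$, $\Lambda$ or the island.

Add the probe $p=N^{-1}1_{Q(2KN)\setminus Q(KN)}1_{\chi=1}$. Index $S$ by the island, the exterior of the moat, and $\supp p$:
$$S=\begin{pmatrix}r_0&t_0^T&Y_1\\t_0&*&Y_2\\Y_1^T&Y_2^T&M\end{pmatrix},\qquad\delta=\norm{t_0}_2^2+\norm{Y_1}_2^2+\norm{Y_2}_2^2.$$
Set $A_0=\sum_{x,y}|(r_0)_{xy}|^2|x-y|^2$. With probability at least $1/2$,
\begin{equation}\label{three}
\delta\le C/\log K,\qquad\norm{t_0}_2\le Ce^{-cK},\qquad A_0\ge\sigma N^2/2.
\end{equation}
To see the first bound, take $f$ equal to $0$ on the island, $1$ on $Q(2KN)\setminus Q(KN)$ and $2$ outside the moat, with logarithmic interpolation. Then $\delta\le\En(f)$ and $D(f)\le C/\log K$. Now use \eqref{ohm}, lemma \ref{raise} for $\mathsf A\to\mathsf B$, Step 1 and Markov's inequality.

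For the second bound, apply lemma \ref{flux} with $\eta=1/N$ to the sets $\{g>i\}$ of a height function of $Q(2KN)\setminus Q(KN)$. Summing over sources on the island gives $\norm{t_0}_2^2\le Ce^{-cK}\delta$.

For the third, use the resolvent equation across the boundary of $Q(N-R_j)$, whose edges have endpoints on rims. By \eqref{ward} and \eqref{ct}, the entries of $S$ on $Q(N/2)$ are exponentially close to those of the level $j$ system on $\ZZ^2$. The ergodic theorem then gives $A_0\ge(\sigma_j-o(1))N^2$ in probability.

Fix a configuration satisfying \eqref{three}. Replace $-\iota p$ by the real potential $sp$, and put $w=(s+\iota)/(s-\iota)$. This is the state $\mathsf B'$ for the potential $\omega+sp$. By the resolvent equation, the blocks $r_0$ and $t_0$ become
\begin{align*}
r(w)&=r_0+wY_1(I-wM)^{-1}Y_1^T,\\
t(w)&=t_0+wY_2(I-wM)^{-1}Y_1^T.
\end{align*}
Below, $\int$ is the average over $|w|=1$, which corresponds to the Cauchy law for $s$. Both functions are analytic in the disc. Unitarity and the mean value property give
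\begin{equation}\label{small}
\int\big(\norm{r-r_0}_2^2+\norm t_2^2\big)\le\delta.
\end{equation}
By \eqref{range}, $\norm{X_it(w)}_2\le CP\norm{t(w)}_2$ for $|w|=1$ and for $w=0$, where $X_1,X_2$ are the coordinates. On the circle $\En(X,\phi)=A-B$, where
$$A=\sum_i\big(\norm{[X_i,r]}_2^2+2\norm{tX_i}_2^2\big),\qquad B=2\sum_i\tr(X_it^*X_it).$$
From \eqref{three} and \eqref{small}, for $K$ large,
\begin{equation}\label{AB}
\begin{gathered}
\int|A-A_0|\le C\big(N\sqrt{\delta A_0}+N^2\delta\big)\le A_0/16,\\
\int|B|\le CK^2N^2.
\end{gathered}
\end{equation}
Continue $B$ to a rational function by writing $t^*=t_0^*+\overline{Y_1}(w-M^*)^{-1}Y_2^*$. Define
$$\Psi(w)=\frac{\det(w-M^*)}{\det(I-wM)}\,\big(A_0-B(w)\big).$$
This function has no poles in the closed disc, and $|\Psi|=|A_0-B|$ on the circle.

Since $\tr(I-M^*M)\le\delta$, we have $|\det M|^2\ge1-\delta$ and $\norm{M^{-1}}\le2$. Therefore $|B(0)|\le CNP\norm{t_0}_2\le CK^2e^{-cK}N^2$. We fix $K$ so large that all the above holds and $|\Psi(0)|\ge A_0/2$.

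Subharmonicity of $|\Psi|^{1/2}$ and \eqref{AB} now give
\begin{gather*}
\int|A-B|^{1/2}\ge(A_0/2)^{1/2}-(A_0/16)^{1/2}\ge\tfrac25A_0^{1/2},\\
\int|A-B|\le C(K,\sigma)A_0.
\end{gather*}
By the Paley-Zygmund inequality, $|A-B|\ge A_0/25$ on a set of $w$ of measure at least $c(K,\sigma)$. So, by Fubini, there is a deterministic $s$ with $|s|\le C(K,\sigma)$ such that
$$|\En(X,\phi)|\ge\sigma N^2/50$$
holds for the potential $\omega+sp$ with probability at least $c'(K,\sigma)$. Given the potential, this event does not involve the labels in the moat. For this shift the sum in \eqref{shift} is at most $16K^2s^2$. Cauchy-Schwarz therefore gives a similar lower bound on the probability for the unshifted potential. This proves \eqref{nonharm}.

\medskip\noindent{\bf Step 3: a strict gain.}
Let $\phi_1,\dots,\phi_n$ be the functions of Step 2 for the $n=|\Lambda|/P^2$ islands. For $0<\tau<1$, define $U$ using the $2^n$ functions $X+\tau\sum_i\pm\phi_i$, and $F=CX$. The best choice of signs and \eqref{nonharm} give
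$$\EE U_{\mathsf B'}\le(1+C\tau^2)\,\EE\En_{\mathsf B'}(X)-2\tau c_*|\Lambda|.$$
In the state $\mathsf C'$ every $\phi_i$ vanishes on $\supp a$, so $U_{\mathsf C'}=\En_{\mathsf C'}(X)-n\log2$.

Apply lemma \ref{raise} to $\En(X)$ for $\mathsf A\to\mathsf B\to\mathsf C\to\mathsf D$, and to $U$ for $\mathsf B\to\mathsf C$. The set $Z$ is non-empty only for $\mathsf B\to\mathsf C$. There $|Z|\le Cn$ and $\EE W_y(X)\le CP^2$. So each use of the lemma costs at most $C2^{-j}|\Lambda|$. Together with the deletion bound of Step 1, letting $|\Lambda|\to\infty$ gives
$$\sigma_J\le(1+C\tau^2)\sigma_j-2\tau c_*+C2^{-j}+C\lambda_JP^2+P^{-2}.$$
Letting $J\to\infty$ and then $j\to\infty$, we get $2\tau c_*\le C\tau^2\sigma$. This fails for small $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We check the hypothesis of lemma \ref{crit} along $N=R_J$. Let $r=4^kR_J\le R_J^2$ and $\Lambda=Q(8r)\setminus Q(2r)$. Take a $C/r$-Lipschitz function $f$ with values in $[0,1]$, equal to $0$ on $Q(3r)$ and to $1$ outside $Q(4r)$.

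Fix $j$. At level $j$ without probes,
$$\EE\En(f)\le Cr^{-2}\EE\En(X)\le C\sigma_j+o(1)$$
as $J\to\infty$, uniformly in $k$. Adding the probe $p_r+p_{4r}$ changes this by $o(1)$, by lemma \ref{uc}(3). Raising $\Lambda$ to level $J$ adds at most $C2^{-j}$, by lemma \ref{raise}. Since $\EE W_x(f)\le C$ at free sites, deleting the level $J$ absorption adds at most $C\lambda_Jr^2=o(1)$, by lemma \ref{super}.

Only the probe now remains, and $t(r)^2\le\En(f)$. Hence
$$\limsup_{J\to\infty}\ \max_k\ \EE\,t(4^kR_J)^2\le C(\sigma_j+2^{-j}).$$
The right side tends to zero as $j\to\infty$, by lemma \ref{zero}. So lemmas \ref{edge} and \ref{crit} give (P) for every $E\in\RR$.

By (P) and Jensen's inequality, for each $E$ there is a square in which the left side of \eqref{fv} is less than $1/2$. That expression is continuous in $E$, because the $\frac12$-moments of the Green function are bounded uniformly in $E$. So \eqref{fv} holds on an interval around each $E$. Finitely many such intervals cover $[-4,4]+\supp\rho$, which contains the spectrum. Theorem \ref{asfh} now gives \eqref{corr}.\qed

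\subsection{Proof of Corollary \ref{cor}}

Part (2) follows by taking $g(E)=e^{-\iota tE}$ in \eqref{corr}. Pure point spectrum and exponential decay of the eigenfunctions are standard consequences of \eqref{corr}, see \cite[Chapter 7]{AW}. The eigenvalues are simple by \cite{S94}. The fractional moment bound in theorem \ref{asfh} now holds near every energy, so part (3) follows from Minami's theorem \cite{Min}; see also \cite[Chapter 17]{AW}.\qed

\section{Important Results}

This section contains the local estimates used above. Its constants do not depend on the size of a cell. Functions $u$ may take values in a Hilbert space, with norm $\norm\cdot$. We abbreviate $W_x=W_x(F)$.

The first lemma is where the symmetry $S^T=S$ and the rank one structure of the potential are essential.

\begin{lemma}\label{super}
As a function of $(\omega_x,a_x)$, the quantity $U$ is superharmonic, and $|\nabla U|\le24W_x$.
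\end{lemma}
\begin{proof}
First take $U=\En(f)$ with $f$ scalar. We may assume $f(x)=0$. Krein's formula gives, for $y,y'\ne x$,
\begin{gather*}
\gamma:=G(x,x)=\frac1{\omega_x-\iota a_x-\Sigma},\qquad a_y^{1/2}G(x,y)=\gamma h_y,\\
S_{yy'}=S'_{yy'}+2\iota\gamma h_yh_{y'}.
\end{gather*}
Here $S'$ is the unitary matrix of the system with $x$ deleted, and $\Sigma,h,S'$ do not depend on $(\omega_x,a_x)$. By unitarity,
\begin{align*}
\En(f)&=2\sum_yf(y)^2-2\sum_{y,y'}f(y)f(y')|S_{yy'}|^2\\
&=\text{const}+\Re(\beta\gamma)-8|\gamma|^2\Big(\sum_yf(y)|h_y|^2\Big)^2,
\end{align*}
where $|\beta|\le8\norm{fh}^2$. This is superharmonic. By \eqref{ward}, $|\gamma|\norm h^2\le1$. So the gradient is at most $24|\gamma|^2\norm{fh}^2=24W_x(f)$. For vector valued $f$, add the components. Finally, \eqref{U} is a concave increasing function of the numbers $\En(f)$, and its partial derivatives sum to one.
\end{proof}

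Let $B\subset\Lambda$ be a square of side $R$. Let $z\in B$, and let $o_B$ be the oscillation of $F$ within distance $10$ of $B$. Define
\begin{equation}\label{udef}
u(x)=\Big(a_y^{1/2}|F(y)-F(z)|\,G(x,y)\Big)_{y\in\Lambda\setminus B_{+10}}.
\end{equation}
Then $u=Gg$ for a source $g$ which vanishes on $B_{+10}$. By \eqref{ward}, for $x\in B_{+10}$,
\begin{equation}\label{nearfar}
\begin{aligned}
W_x&\le2\norm{u(x)}^2+2o_B^2\,\Im G(x,x),\\
\norm{u(x)}^2&\le2W_x+2o_B^2\,\Im G(x,x).
\end{aligned}
\end{equation}
For disjoint squares of side $R$ we have $\sum_Bo_B^2\le CR\,D(F)$.

\begin{lemma}\label{uc}
\begin{enumerate}
\item If $Lu=g$, then for $x\in B$
$$\norm{u(x)}\le C^{d(x)}\big(\max_{\Gamma_B}\norm u+\max_B\norm g\big).$$
Both maxima may be restricted to sites within distance $3d(x)$ of $x$.
\item If $a\ge\eta$ on $\Gamma_B$, then $|G(x,y)|\le C^R/\eta$ for $x,y\in B$. If $\Lambda$ is tiled by such squares, then $\norm G\le C^R/\eta$.
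\item If $a$ varies with speed at most $\delta$, and only inside disjoint such squares, then $U$ varies with speed at most $\delta C^R\eta^{-1}(\En(F)+D(F))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e,e'$ be orthogonal unit vectors. The equation at $x+e$ bounds $\norm{u(x)}$ by $\norm{g(x+e)}$ plus $C$ times the largest value of $\norm u$ at $x+e$, $x+2e$ and $x+e\pm e'$. Iterating gives a walk in the direction $e$. It loses a factor $C$ per step and cannot jump over a double layer. Walking towards the nearest side proves (1).

By \eqref{ward}, $|G|\le1/\eta$ on $\Gamma_B\times\Gamma_B$. Apply (1) in each variable to get the first part of (2). For the second part, (1) gives
$$\norm u^2\le C^R\big(\eta^{-1}|\Im\langle u,Lu\rangle|+\norm{Lu}^2\big)$$
for every $u\in\ell^2(\Lambda)$. The same holds for $L^*=\overline L$.

Finally (1), (2) and \eqref{nearfar} give $W_x\le C^R\eta^{-1}(\sum_{y\in\Gamma_B}a_yW_y+o_B^2)$ on $B$. So (3) follows from lemma \ref{super}.
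\end{proof}

\begin{lemma}\label{flux}
Let $A_0\supset\dots\supset A_n$ and $x\notin A_0$. Suppose that for $0<i<n$, every edge leaving $A_i$ joins $A_i\setminus A_{i+1}$ to $A_{i-1}\setminus A_i$, and that $a\ge\eta$ at both its endpoints. Then the sums $I_i=\sum_{y\in A_i}a_y|G(y,x)|^2$ satisfy
$$I_n\le(1+\eta/2)^{-\lfloor n/2\rfloor}I_0.$$
\end{lemma}
\begin{proof}
Let $u=G\delta_x$. The imaginary part of $\langle1_{A_i}u,Lu\rangle=0$ bounds $I_i$ by the sum of $|u(y)||u(y')|$ over the edges leaving $A_i$. So $I_{i+1}\le I_i\le2\eta^{-1}(I_{i-1}-I_{i+1})$.
\end{proof}

In the next lemma we condition on all labels and on all potentials except those declared free. The source in $u=Gg$ is fixed. A superscript $[y]$ means that $\omega_y$ is replaced by $-\iota$. The resolvent equation gives
\begin{equation}\label{close}
\norm{u(y)}\le C(1+|G(y,y)|)\,\norm{u^{[y]}(y)}.
\end{equation}

\begin{lemma}\label{onesite}
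Let $y$ be free and let $0<\epsilon<1$.
\begin{enumerate}
\item $\EE\,\Im G(y,y)\le C$. If $x$ is also free, then $\PP(|G(x,y)|>T)\le C/T$.
\item $\norm{u^{[y]}(x)}^2\le C\,\EE\norm{u(x)}^2$ for every $x$, when only $\omega_y$ is averaged.
\item $\PP\big(\norm{u(x)}<\epsilon|G(x,y)|\norm{u(y)}\big)\le C\epsilon$ for every $x$.
\item If $x,y$ are neighbours and all their neighbours in $\Lambda$ are free, then $\PP\big(\norm{u(x)}<\epsilon\norm{u(y)}\big)\le C\epsilon^{1/9}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first bound in (1) follows by integrating $\Im(\omega_y-\iota a_y-\Sigma)^{-1}$. For the second, apply theorem \ref{weak} to the block of $G$ on $\{x,y\}$, shifting $\omega_x$ and $\omega_y$ together.

Put $v=\omega_y$. By Cramer's rule, $u(x)=(u_0+vu_1)/\det L$, and $\det L$ is affine in $v$. We have
$$|\det L/\det L^{[y]}|=|1+(v+\iota)G^{[y]}(y,y)|\le C.$$
Also $\norm{u_0-\iota u_1}^2\le C\,\EE\norm{u_0+vu_1}^2$, since $v$ is not constant. This proves (2).

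The same formula gives $\norm{\partial_vu(x)}\le(|v-v_1|^{-1}+|v-v_2|^{-1})\norm{u(x)}$ for some $v_1,v_2$ independent of $v$. Since $\partial_vu(x)=-G(x,y)u(y)$, (3) follows.

By (3), part (4) follows once we show $\PP(|G(x,y)|<\epsilon)\le C\epsilon^{1/8}$. Let $\mathcal N$ consist of $x$, $y$ and their neighbours, so $|\mathcal N|\le8$. Set all potentials on $\mathcal N$ equal to $-\iota t$, with $t$ a large constant. The block of $G$ on $\mathcal N$ then has norm at most $1/t$. The equation at $y$ gives $G(y,y)=\iota/t+O(t^{-2})$, and $G(y,x')=O(t^{-2})$ for $x'\in\mathcal N\setminus\{y\}$. The equation at $x$ then gives $|G(x,y)|\ge1/(2t^2)$.

Let $d_0$ be the value of $\det L$ at this point. As above, $|\det L|\le C|d_0|$ for the real potentials. The polynomial $G(x,y)\det L/d_0$ is affine in each potential on $\mathcal N$. It has modulus at least $c$ at this point, so one of its coefficients has modulus at least $c$. By induction on the number $n$ of variables, such a polynomial has modulus less than $\epsilon$ with probability at most $C\epsilon^{1/n}$.
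\end{proof}

We now construct the trap. Let $B$ be a $j$-cell, and write $R=R_j$, $\ell=R_{j-1}=R^{1/10}$. Move the origin to the middle of $B$ and put $z=z_B=(1,1)$. With $q,n_*$ from \eqref{vstar} and a small constant $\mu>0$, define
\begin{align*}
\psi(x)&=\sin\frac{\pi n_*x_1}q\,\sin\frac{\pi n_*x_2}q\,A(x),\\
A(x)&=e^{-\mu\max(h(x_1),h(x_2))},
\end{align*}
where $h(n)$ is the integer nearest to $|n|/q$. Set $\kappa=\kappa_j=e^{-\mu R/(2q)}$. Then $A(x)$ is comparable to $\kappa e^{\mu d(x)/q}$.

Call $x$ \emph{nodal} if $q$ divides $x_1$ or $x_2$. At nodal sites $\psi=\Delta\psi=0$, because $h$ is constant near multiples of $q$. At the other sites put $V=E-\Delta\psi/\psi$, so that $V=v_*+O(\mu)$. We take $\mu$ so small that $\rho_2\ge c$ near all values of $V$.

The nodal lines cut $\ZZ^2$ into \emph{blocks} of side $q-1$. On each block $\psi$ is an eigenvector, with eigenvalue $E$, of the restriction of $\Delta+V$. This eigenvalue is simple, with a gap at least $c$. To see this, note that each $\cos(\pi n/q)$, $0<n<q$, is up to sign one of the rationally independent numbers $\cos(2\pi m/q)$, $0<m<q/2$. (Cyclotomic fields are used for a similar purpose in \cite[Lemma 4.2]{Mal}.) Hence
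$$\cos(\pi n/q)+\cos(\pi n'/q)=2\cos(\pi n_*/q)$$
forces $n=n'=n_*$. This proves the claim for $\mu=0$, and the gap persists for small $\mu$.

Let $\Tr=\Tr_B$ be the event that all labels in the core equal $2$, and that $|\omega_x-V(x)|\le e^{-R^2}$ at all non-nodal sites $x\ne z$ of the core. Let $\Tr'\subset\Tr$ be the event that moreover $\sqrt\kappa\le\omega_z-V(z)\le2\sqrt\kappa$. Then $\PP(\Tr)\ge e^{-2R^4}$ and $\PP(\Tr'\mid\Tr)\ge c\sqrt\kappa$.

For the last two lemmas, $R$ is large and
$$a=a'+\lambda b_B,\qquad e^{-R^{60}}\le\lambda\le e^{-R^2}.$$
Here $a'$ is the sum of a probe and of multiples of functions $b_{B'}$, for other cells $B'$ whose cores do not meet $B_{+10}$ and whose rims do not meet the core of $B$. This is the situation in lemma \ref{raise}. All sites of $B_{+10}$ outside the core are free, and so are $z$ and the nodal sites. The function $u$ is that of \eqref{udef}. Let $\partial B$ be the set of endpoints of the edges joining $B$ to $\Lambda\setminus B$.

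\begin{lemma}\label{trap}
\begin{enumerate}
\item On $\Tr$ we have $\norm{u^{[z]}(z)}\le\kappa e^{C\ell}\max_{\Gamma_B}\norm{u^{[z]}}$.
\item Condition on $\Tr'$, on all labels, and on the potentials outside $B_{+2}$. With probability at least $1-e^{-10\ell}$,
\begin{equation}\label{amp}
\sum_{y\in\partial B}\norm{u(y)}^2\le\kappa^{-1}e^{C\ell^3}\norm{u(z)}^2.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tilde\psi=\psi1_{\{d\ge2\ell\}}$. On $\Tr$ there is no probe in the core, so
\begin{equation}\label{res}
L\tilde\psi=(\omega_z-V(z))\psi(z)\delta_z+r+r'.
\end{equation}
Here $r$ is supported at depths $2\ell-1$ and $2\ell$, with $|r|\le\kappa e^{C\ell}$. The function $r'$ is supported in the core, with $|r'|\le e^{-R^2}$. For (1), take $\omega_z=-\iota$ and pair \eqref{res} with $u^{[z]}$, using $L^T=L$. Then bound the terms with $r$ and $r'$ by lemma \ref{uc}(1).

For (2), put $\epsilon=e^{-99\ell}$. By lemma \ref{onesite}, the following hold together except with probability $e^{-10\ell}$:
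\begin{itemize}
\item[(a)] $|G(x,y)|\le e^{11\ell}$ for all $x,y\in B$ which are nodal or outside the core;
\item[(b)] $\norm{u(z)}\ge\epsilon|G(z,y)|\norm{u(y)}$ for all $y\in\Gamma_B$;
\item[(c)] $\norm{u(x)}\ge\epsilon\norm{u(y)}$ for all neighbours $x,y\in\Gamma_B\cup\partial B$.
\end{itemize}
By (a) and lemma \ref{uc}(1), $|G|\le C^R$ on $B\times B$. So the contribution of $r'$ is negligible below. Put $\varphi=G(r+r')$. Then \eqref{res} reads
\begin{equation}\label{column}
(\omega_z-V(z))\psi(z)\,G\delta_z=\tilde\psi-\varphi.
\end{equation}
By (a), $|\varphi|\le m:=\kappa e^{C\ell}$ at nodal sites and outside the core. So \eqref{column} gives $|G(z,y)|\le1$ on $\supp r$. Enlarging $C$, we get $|\varphi(z)|\le m$ as well.

On each block $b$ inside the core, the restriction of $\Delta+V-E$ maps $\varphi|_b$ to a vector of size $O(m)$. The spectral gap gives $\varphi=\beta_b\psi+O(m)$ on $b$, for some number $\beta_b$. For the block containing $z$, $\beta_b=O(m)$.

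Let $x$ be a nodal site with $x+e\in b$ and $x-e\in b'$. The equation at $x$ gives $\varphi(x+e)+\varphi(x-e)=O(m)$, while $\psi(x+e)=-\psi(x-e)$. Hence $|\beta_b-\beta_{b'}|\le Cm/A(x)$. Sum this along a chain of blocks moving outwards from $z$, along which $A$ decreases. We obtain $|\varphi|\le CRm$ on all these blocks.

At a non-nodal site $x$ of depth at least $\ell^2$, we have $|\psi(x)|\ge c\kappa e^{c\ell^2}$, which is much larger than $Rm$. So \eqref{column} gives $|G(z,x)|\ge\sqrt\kappa$.

Given $y_0\in\partial B$, choose such an $x$ within distance $C\ell^2$ of $y_0$. Lemma \ref{uc}(1), applied to $G\delta_z$, gives $y\in\Gamma_B$ within distance $C\ell^2$ of $y_0$ with $|G(z,y)|\ge C^{-\ell^2}\sqrt\kappa$. Use (c) along a path from $y_0$ to $y$, and then (b). This gives $\norm{u(z)}\ge\sqrt\kappa\,e^{-C\ell^3}\norm{u(y_0)}$, and \eqref{amp} follows.
\end{proof}

The last lemma shows that the absorption of a cell can be lowered with a very small relative error. We write $\varepsilon=\varepsilon_j$.

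\begin{lemma}\label{cell}
\begin{multline*}
-\sum_x\EE\big[b_B(x)\,\partial_{a_x}U\big]\le R^{62}o_B^2\\
+e^{-\ell}\,\EE\Big[\sum_xb_B(x)\norm{u(x)}^2+\varepsilon\sum_{y\in B_{+2}\setminus B}\norm{u(y)}^2\Big].
\end{multline*}
\end{lemma}
\begin{proof}
Let $\mathcal G$ be generated by the labels outside the core and the potentials outside $B_{+1}$. It is independent of $\Tr$. Fix a constant $C_0$ which bounds all diagonal entries of $L$ that occur. Consider the invertible matrices $L'$ which differ from $L$ only in the diagonal entries on $B_{+1}$, these entries being at most $C_0$ in modulus. Put
$$\WW=\inf_{L'}\sum_{y\in\partial B}\norm{u'(y)}^2,\qquad u'=(L')^{-1}g.$$
This quantity is $\mathcal G$-measurable.

\medskip\noindent{\bf Step 1: integration by parts.}
Let $x\in\supp b_B$, and let $\varrho$ be the density of $\omega_x$ given its label. Regard $U$ and $W_x$ as functions of the potential $v$ and the absorption $t$ at $x$. Put $m(t)=\int\partial_tU\,\varrho\,dv$. By superharmonicity, $m'(t)\le\int\partial_vU\,d\varrho$. Lemma \ref{super} therefore gives
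\begin{equation}\label{ibp}
\begin{aligned}
-m(a_x)\le{}&24\int W_x(v,a_x+1)\varrho(v)\,dv\\
&+24\int_{a_x}^{a_x+1}\!\!\int W_x(v,t)\,|d\varrho|(v)\,dt.
\end{aligned}
\end{equation}
Note that $\int_{a_x}^{a_x+1}dt/t\le CR^{60}$.

Let $x\in\Gamma_B$ and fix $v,t$. For any $L'$ as above, $L(1_{\Lambda\setminus B}u')-g$ is supported on $\partial B$, and its norm is at most $C\norm{1_{\partial B}u'}$. Hence
$$\norm{u(x)}^2\le C\,\WW\sum_{y\in\partial B}|G(x,y)|^2.$$
For free $y\ne x$ we have $t|G(x,y)|^2\le\Im G(y,y)$, whose average over $\omega_y$ is bounded. The equation at a neighbour of $x$ in $B$ bounds $|G(x,x)|$ by such entries. Also $\Im G(x,x)\le1/t$. So by \eqref{nearfar}, the mean of $W_x(v,t)$ given $\mathcal G$ and the variables in the core is at most $C(R\WW+o_B^2)/t$.

For $x=z$ we are on $\Tr$, so $\varrho=\rho_2$ has a bounded derivative. By \eqref{close} and $\int|G(z,z)|^2dv\le\pi/t$, both integrals over $v$ in \eqref{ibp} are at most $C(\norm{u^{[z]}(z)}^2+o_B^2)/t$. Now use lemma \ref{trap}(1) and lemma \ref{onesite}(2) for this term. Since $\EE b_B(x)=2\varepsilon$ on the rim, we obtain
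\begin{multline}\label{err}
-\sum_x\EE\big[b_B(x)\,\partial_{a_x}U\big]\le R^{62}o_B^2+CR^{62}\varepsilon\,\EE\WW\\
+\kappa^2e^{C\ell}\,\EE\Big[1_\Tr\sum_{y\in\Gamma_B}\norm{u(y)}^2\Big].
\end{multline}
The last term is within the claimed bound, because $b_B\ge\kappa^{7/4}1_\Tr$ on the rim.

\medskip\noindent{\bf Step 2: the trap dominates $\WW$ outside a rare event.}
Let $\mathcal B\in\mathcal G$ be the event that, given $\mathcal G$ and $\Tr'$, the inequality \eqref{amp} fails with probability more than $1/2$. Since $\WW\le\sum_{\partial B}\norm u^2$ in every configuration,
\begin{equation}\label{good}
\begin{aligned}
\varepsilon\,\EE[\WW1_{\mathcal B^c}]&\le2\varepsilon\kappa^{-1}e^{C\ell^3}\EE\big[\norm{u(z)}^2\mid\Tr'\big]\\
&\le\kappa^{1/4}e^{C\ell^3}\EE\big[1_\Tr\norm{u(z)}^2\big].
\end{aligned}
\end{equation}
Let $Y=B_{+2}\setminus B_{+1}$. By lemma \ref{trap}(2), the probability of $\mathcal B$, given everything except the potentials on $Y$, is at most $2e^{-10\ell}$.

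\medskip\noindent{\bf Step 3: the rare event carries little weight.}
Given $\mathcal G$, with probability at least $1/2$ we have $|G(x,x)|\le CR$ for all $x\in\partial B$. So \eqref{close} gives
\begin{equation}\label{sub}
\EE[\WW1_{\mathcal B}]\le CR^2\sum_{x\in\partial B}\EE\big[\norm{u^{[x]}(x)}^21_{\mathcal B}\big].
\end{equation}
Fix $x\in\partial B$. Write $w=u^{[x]}$, $G'=G^{[x]}$ and $T=e^{2\ell}$. For $y\in Y$ let $\mathcal B_y=\{|G'(x,y)|>T\}$.

By \eqref{ward}, $|G'(x,y)|^2\le|G'(y,y)|$. So on $\mathcal B_y$ we have $|G'(y,y)|>T^2$ and $|G'(x,y)/G'(y,y)|<1/T$. Thus $\mathcal B_y$ has probability at most $CT^{-2}$ in the variable $\omega_y$. Let $\hat w$ be $w$ with $\omega_y$ resampled. The resolvent equation gives
$$w(x)-\hat w(x)=\frac{G'(x,y)}{G'(y,y)}\big(w(y)-\hat w(y)\big).$$
Therefore
$$\EE\big[\norm{w(x)}^21_{\mathcal B_y}\big]\le CT^{-2}\,\EE\big[\norm{w(x)}^2+\norm{w(y)}^2\big].$$
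Next let $\check w$ be $w$ with all potentials on $Y$ resampled. Outside $\bigcup_y\mathcal B_y$, the resolvent equation gives
$$\norm{w(x)}^2\le CRT^2\sum_{y\in Y\cup\{x\}}\norm{\check w(y)}^2.$$
Given $\check w$, the event $\mathcal B$ has probability at most $2e^{-10\ell}$. Add these bounds, return from $w$ to $u$ by lemma \ref{onesite}(2), and insert the result in \eqref{sub}. This yields
\begin{equation}\label{bad}
\EE[\WW1_{\mathcal B}]\le e^{-3\ell}\,\EE\sum_{y\in\partial B\cup Y}\norm{u(y)}^2.
\end{equation}
The set $\partial B\cup Y$ is contained in $\Gamma_B\cup(B_{+2}\setminus B)$, and $b_B\ge\varepsilon$ on $\Gamma_B$. Since $\kappa=e^{-c\ell^{10}}$, inserting \eqref{good} and \eqref{bad} in \eqref{err} proves the lemma.
\end{proof}

\appendix
\section{Appendix}

We state the two results from the literature which are used in the proof of theorem \ref{main}. The first is the finite dimensional case of a weak $L^1$ estimate. Its constant does not depend on the dimension.

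\begin{theorem}[{\cite[Lemma 3.1]{AENSS}}]\label{weak}
There is a universal constant $C$ such that for every square matrix $A$ with $\Im A\le0$, all matrices $M_1,M_2$ of compatible sizes, and all $T>0$,
$$\big|\{s\in\RR:\norm{M_1(s+A)^{-1}M_2}_2>T\}\big|\le C\norm{M_1}_2\norm{M_2}_2/T.$$
\end{theorem}

The second is the finite volume criterion of Aizenman-Schenker-Friedrich-Hundertmark, together with its dynamical consequence.

\begin{theorem}[{\cite[Theorems 1.2 and A.1]{ASFH}}]\label{asfh}
Let $\rho$ be bounded with compact support. For every sufficiently small $s>0$ there is a constant $C_s$ with the following property. Let $\Lambda\ni0$ be finite, and let $\mathcal O$ be the set of edges $(y,y')$ with $y\in\Lambda$ and $y'\notin\Lambda$. Suppose that
\begin{equation}\label{fv}
(1+C_s|\mathcal O|)^2\sum_{(y,y')\in\mathcal O}\EE|(H_\Lambda-E)^{-1}(0,y)|^s\le\tfrac12
\end{equation}
for all $E$ in a compact interval $I$. Then the $s$-th moments of the Green function decay exponentially, uniformly for $E\in I$. Moreover \eqref{corr} holds with the supremum restricted to functions supported in $I$.
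\end{theorem}

\end{document}
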